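\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb, mathtools, enumitem}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\e}{\mathrm e}
\newcommand{\dn}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathcal}
\DeclareMathOperator{\tr}{tr}

\title{The Bramson correction for order-preserving KPP recursions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Weinberger's theorem locates the front of an order-preserving recursion to within $o(n)$.
  For nondegenerate recursions of KPP type in any dimension, we locate the front to within $o(1)$ and prove convergence to traveling waves, uniformly in the direction.
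  The recursion need not be linearizable at zero.
  We give a formula for the logarithmic delay in terms of two matrices.
  It yields the coefficient $\frac{d+2}{2}$ of Bramson and G\"artner when they coincide, but in general it depends on the model and on the direction.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns invasions governed by a recursion
\begin{equation}
  \label{eq:main}
  u_{n+1} = Q[u_n].
\end{equation}
The unknown $0 \leq u_n \leq 1$ is a population density on $\R^d$ or $\Z^d$, possibly with several types.
We assume no formula for $Q$.
We ask that it preserve order, commute with translations, and satisfy the KPP and regularity conditions listed below.
Examples include the time-one maps of the classical Fisher--KPP equation, of its periodic variants, and of the nonlocal equation
\begin{equation}
  \label{eq:nonlocal}
  \partial_t u = J \ast u - u + f(u).
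\end{equation}

Weinberger~\cite{W82} proved that localized solutions of \eqref{eq:main} fill a convex set $n \m W$, up to an error $o(n)$.
His theorem and its extensions to systems and periodic media~\cite{Lui, W02, LZ} show that the existence of a spreading speed is a consequence of order and symmetry.

The next term is known for particular equations.
For $\partial_t u = \Delta u + u - u^2$, the front lies at radius
\begin{equation}
  \label{eq:classical}
  2t - \frac{d+2}{2} \log t + O(1).
\end{equation}
This is due to Bramson~\cite{B78, B83} when $d = 1$ and to G\"artner~\cite{Gartner} in general, and the bounded term converges in each direction~\cite{B83, NRR, RRR}.
Graham~\cite{Graham} proved the analogue of \eqref{eq:classical} for \eqref{eq:nonlocal} on the line, including reactions that come from no branching process.
See also~\cite{Roq} for convergence to a wave, \cite{BFRZ} for the lattice $\Z$, and \cite{Aidekon} for branching random walks.

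Anisotropic problems are less well understood.
Roquejoffre and Zhang obtained the logarithmic term for smooth symmetric kernels in $\R^d$; see the account in~\cite{HW}.
In periodic media the front has been located to within $O(1)$, in~\cite{HNRR16} for $d = 1$ and in~\cite{Shabani} for $d \geq 2$.
In the latter case, convergence to fronts is known along sequences of times~\cite{Rossi}.
On $\Z^d$, the bounds of~\cite{Hu, HW} match only along coordinate axes.

These results suggest that the delay, like the speed, has a structural cause.
However, each of them concerns an equation that becomes \emph{linear} as $u \to 0$.
In general, the low-density limit of \eqref{eq:main} is only \emph{homogeneous}.
This happens in two-sex models, where births depend nonlinearly on the local sex ratio at every density~\cite{MSIN}.
In this work we determine the delay for general recursions, and we find that its coefficient can differ from $\frac{d+2}{2}$.

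We turn to the hypotheses.
Let $\G$ be $\R^d$ or $\Z^d$, let $\Omega$ be a measurable space of types, and let $X \coloneqq \G \times \Omega$.
In a scalar homogeneous model $\Omega$ is a point, and in a periodic medium it is the unit cell.
We write $\omega_x$ for the type of $x \in X$.
In expressions such as $\lambda \cdot x$ or $|y - x|$, a point stands for its position in $\G$.
All functions are measurable.
A \emph{kernel} is a translation-invariant family of positive measures $K(x, \dn y)$ on $X$ with $\sup_x \int \e^{A|y - x|} K(x, \dn y) < \infty$ for every $A$.

The map $Q$ acts on functions $X \to [0,1]$.
Its \emph{leading edge} $M$ acts on nonnegative functions of at most exponential growth.
We assume that there are a kernel $K$ and an exponent $\gamma > 0$ such that:
\begin{enumerate}[label = \textup{(H\arabic*)}, leftmargin = 4em, itemsep = 1ex, topsep = 1ex, series = hyp]
\item
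  \label{H:order}
  $Q$ and $M$ preserve order and commute with translations by $\G$, and $M[\theta u] = \theta Mu$ for $\theta \geq 0$.
  Both $|Qu - Qu'|$ and $|Mu - Mu'|$ are at most $K|u - u'|$.

\item
  \label{H:KPP}
  $Mu - K[u^{1 + \gamma}] \leq Qu \leq Mu$ whenever $0 \leq u \leq 1$.

\item
  \label{H:exp}
  There are smooth maps $\lambda \mapsto R(\lambda)$ and $\lambda \mapsto \chi_\lambda$, from $\R^d$ to $\R$ and to the bounded functions on $\Omega$, such that $R(0) > 0$ and
  \begin{equation*}
    M e_\lambda = \e^{R(\lambda)} e_\lambda \quad \text{for} \quad e_\lambda(x) \coloneqq \e^{-\lambda \cdot x + \chi_\lambda(\omega_x)}.
  \end{equation*}
\end{enumerate}
Thus \ref{H:KPP} is the KPP condition and $R$ is the dispersion relation.
Next, we ask that $M$ have a mixing derivative at each exponential.
Set $T_\lambda g \coloneqq \log \big(M[e_\lambda \e^g] / M e_\lambda\big)$.
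We assume that there are Markov kernels $P_\lambda$ with the following properties, locally uniformly in $\lambda$.
\begin{enumerate}[resume* = hyp]
\item
  \label{H:smooth}
  For all $B, \Lambda \geq 0$ there is $C$ such that, if $|g(y)|, |g'(y)| \leq B + \Lambda |y - x|$, then
  \begin{equation*}
    |T_\lambda g - T_\lambda g' - P_\lambda(g - g')|(x) \leq C (\|g\| + \|g'\|) \|g - g'\|,
  \end{equation*}
  where $\|g\|^2 \coloneqq \int g(y)^2 \e^{C \Lambda |y - x|} P_\lambda(x, \dn y)$.

\item
  \label{H:mix}
  There are $m \geq 1$, $c_0 > 0$, and a probability measure $\nu_\lambda$ on $X$ such that $P_\lambda^m(x, \cdot) \geq c_0 \nu_\lambda$ whenever $|x| \leq 1$.
\end{enumerate}
When $M$ is itself a kernel, \ref{H:smooth} is automatic.

We attach two matrices to each $\lambda$:
\begin{equation*}
  S \coloneqq \nabla^2 R(\lambda) \quad \text{and} \quad D \coloneqq \lim_{k \to \infty} k^{-1} \operatorname{Cov} Y_k,
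\end{equation*}
where $(Y_k)$ is the Markov chain with kernel $P_\lambda$.
We show in Section~\ref{sec:walk} that $D$ exists and is positive definite.
The spreading shape is
\begin{equation*}
  \m W \coloneqq \{v \in \R^d \mid \lambda \cdot v \leq R(\lambda) \text{ for all } \lambda \in \R^d\}.
\end{equation*}

\begin{definition}
  A velocity $v \in \m W$ is \emph{regular} if $\lambda \cdot v = R(\lambda)$ for exactly one $\lambda = \lambda_v$, and $S$ is positive definite there.
  Evaluating $S$ and $D$ at $\lambda = \lambda_v$, we then define
  \begin{equation}
    \label{eq:kappa}
    a_v \coloneqq \frac{\lambda \cdot D \lambda}{\lambda \cdot S \lambda} \quad \text{and} \quad \kappa_v \coloneqq \frac 1 2 \tr\big(D S^{-1}\big) + a_v.
  \end{equation}
\end{definition}

Note that $v = \nabla R(\lambda_v)$, and that $\lambda_v \neq 0$ is an outer normal to $\m W$ at $v$.
If $\nabla^2 R > 0$ everywhere and $R$ is superlinear, then $\partial \m W$ is a smooth level set of the Legendre transform of $R$, and all its points are regular.

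Let $\Gamma$ be a compact set of regular velocities on which $\lambda_v$ is continuous.
A solution of \eqref{eq:main} is \emph{admissible} if there are $C_0, \rho > 0$ such that for all $v \in \Gamma$:
\begin{enumerate}[label = \textup{(U\arabic*)}, leftmargin = 4em, itemsep = 1ex, topsep = 1ex]
\item
  \label{U:steep}
  $u_0(x) \leq C_0 \e^{-\lambda_v \cdot x - \rho |x|}$;
\item
  \label{U:pos}
  $u_n(x) \geq \e^{-C_0 n}$ when $n \geq C_0$ and $|x - nv| \leq \rho n$.
\end{enumerate}
The first condition holds for data of bounded support, and for step data on the line.
The second says that some mass, however little, gets ahead of the front.
We describe $u_n$ through the coordinate
\begin{equation*}
  Z = Z_v(n, x) \coloneqq \lambda_v \cdot \xi + \frac{\xi \cdot S^{-1} \xi}{2n} + \kappa_v \log n, \quad \text{where } \xi \coloneqq x - nv.
\end{equation*}

Our first result locates the front and identifies its tail.
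\begin{theorem}
  \label{thm:position}
  Assume \ref{H:order}--\ref{H:mix} and let $u$ be admissible.
  The following hold uniformly in $v \in \Gamma$ and $|x - nv| \leq n^{3/5}$.
  \begin{enumerate}[label = \textup{(\roman*)}, itemsep = 1ex, topsep = 1ex]
  \item
    \label{item:bounds}
    For large $n$, $u_n(x)$ lies between two positive multiples of $(1 + Z_+)^{a_v} \e^{-Z_+}$.
  \item
    \label{item:tail}
    There is a continuous function $\alpha \colon \Gamma \to \R$, depending on $u_0$, such that
    \begin{equation*}
      u_n(x) = (1 + o(1)) \, \e^{\alpha(v) + \chi_{\lambda_v}(\omega_x)} Z^{a_v} \e^{-Z} \quad \text{as } \min\{n, Z\} \to \infty.
    \end{equation*}
  \end{enumerate}
\end{theorem}

To describe the whole profile, we add strict subhomogeneity:
\begin{enumerate}[resume* = hyp]
\item
  \label{H:sub}
  For all $\theta, \eps \in (0, 1)$ there is $\eta > 0$ such that $Q[\theta u](x) \geq (1 + \eta) \theta \, Q[u](x)$ whenever $Q[u](x) \geq \eps$.
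\end{enumerate}

\begin{theorem}
  \label{thm:wave}
  Assume \ref{H:order}--\ref{H:sub} and let $u$ be admissible.
  There are profiles $U_v(s, \omega)$, independent of $u$, such that
  \begin{equation*}
    \lim_{n \to \infty} \; \sup_{v \in \Gamma} \; \sup_{|x - nv| \leq n^{3/5}} \big|u_n(x) - U_v\big(Z - \alpha(v), \omega_x\big)\big| = 0.
  \end{equation*}
  Each $U_v$ is a traveling wave: $U_v(\lambda_v \cdot (x - nv) + s, \omega_x)$ solves \eqref{eq:main} for every $s \in \R$.
  It is nonincreasing in $s$ and continuous in $(v, s)$.
  It tends to a positive steady state $u_*(\omega)$ as $s \to -\infty$, and $U_v \sim \e^{\chi_{\lambda_v}(\omega)} s^{a_v} \e^{-s}$ as $s \to +\infty$.
\end{theorem}

The wave $U_v$ moves in the direction $e = \lambda_v / |\lambda_v|$ at the critical speed $\inf_{s > 0} R(se)/s$.
When all of $\partial \m W$ is regular, we obtain convergence on the whole space.

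\begin{corollary}
  \label{cor:global}
  In Theorem~\ref{thm:wave}, suppose that $\nabla^2 R > 0$, $R$ is superlinear, $\Gamma = \partial \m W$, and $u_0$ has bounded support.
  Let $d_n(x)$ be the signed distance from $x$ to $n \partial \m W$, positive outside, and let $nv$ be a nearest point.
  Then
  \begin{equation*}
    \lim_{n \to \infty} \; \sup_{x \in X} \big|u_n(x) - U_v\big(|\lambda_v| d_n(x) + \kappa_v \log n - \alpha(v), \, \omega_x\big)\big| = 0.
  \end{equation*}
\end{corollary}

Formula \eqref{eq:kappa} explains why the same coefficient appears in all the works cited above.

\begin{proposition}
  \label{prop:DS}
  Assume \ref{H:order}--\ref{H:mix}.
  If $M$ is linear, then $D = S$, so $a_v = 1$ and $\kappa_v = \frac{d+2}{2}$.
  If $M$ is concave, then $D \geq S$ and $\kappa_v \geq \frac{d+2}{2}$.
  If $M$ is convex, both inequalities are reversed.
  In either case, $\kappa_v = \frac{d+2}{2}$ only when $D = S$.
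\end{proposition}

\begin{remark}
  In Section~\ref{sec:examples} we apply these results to equations with a linear leading edge.
  For nonlocal, periodic, and lattice Fisher--KPP equations with $f(u)/u$ strictly decreasing, Corollary~\ref{cor:global} gives convergence to a single critical front in every direction.
  Without that monotonicity, Theorem~\ref{thm:position} still recovers the front position of~\cite{Graham} for regular equations, and it matches the upper bounds of~\cite{Hu, HW} in all directions.
  We make no claim about velocities that are not regular.
\end{remark}

To exhibit other coefficients, we consider a two-sex model of the kind in~\cite{MSIN}.
Let $J_\pm$ be the Gaussian laws on $\R^d$ with means $\pm b$ and identity covariance.
For $r > 1$, define
\begin{equation}
  \label{eq:two-sex}
  Q[u] \coloneqq F\bigg(\Big[\frac{(J_+ \ast u)^q + (J_- \ast u)^q}{2}\Big]^{1/q}\bigg), \quad F(s) \coloneqq \frac{rs}{1 + (r - 1)s}.
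\end{equation}
The choice $q = -1$ is the usual harmonic mating function.

\begin{proposition}
  \label{prop:two-sex}
  Suppose $q \geq 1$, or $q < 0$ and $1 + q|b|^2 > 0$.
  Then Corollary~\ref{cor:global} applies to \eqref{eq:two-sex} whenever $u_0$ has bounded support and positive integral.
  With $\lambda = \lambda_v$ and $\varsigma \coloneqq \cosh^{-2}(q \, b \cdot \lambda)$,
  \begin{equation*}
    \kappa_v = \frac{d - 1}{2} + \frac{1 + \varsigma |b|^2}{2(1 + q \varsigma |b|^2)} + \frac{|\lambda|^2 + \varsigma (b \cdot \lambda)^2}{|\lambda|^2 + q \varsigma (b \cdot \lambda)^2}.
  \end{equation*}
\end{proposition}

When $d \geq 2$ and $\lambda \perp b$, this takes every value in $\big(\frac{d+1}{2}, \infty\big)$ as $q$ and $b$ vary.
Planar solutions in such a direction do not depend on $q$ or $b$ at all.
So the delay of a localized invasion cannot be inferred from the planar front with the same normal.

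Several of our tools are borrowed.
From~\cite{HNRR13, NRR} we take the view that the front acts as an absorbing wall and that its phase is set at the diffusive scale.
Those works, like~\cite{Graham}, then solve a linear Dirichlet problem.
Our problem at the diffusive scale is a viscous Hamilton--Jacobi equation, and the Hopf--Cole transform linearizes it only when $D$ is a multiple of $S$.
We therefore treat \eqref{eq:main} as a monotone scheme in the sense of Barles and Souganidis~\cite{BS}, using the perturbed test functions of Evans~\cite{Evans}.
Similar limit equations were derived for growth models in~\cite{Chatterjee}, and logarithms akin to the trace term in \eqref{eq:kappa} occur in vanishing viscosity limits~\cite{CD}.

Section~\ref{sec:walk} treats the chain $P_\lambda$ and proves Proposition~\ref{prop:DS}.
We locate the front in Section~\ref{sec:position}, prove convergence in Section~\ref{sec:convergence}, and work out the examples in Section~\ref{sec:examples}.
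The appendix constructs the barriers on which these arguments rest.

\section{The linearized walk}
\label{sec:walk}

In this section we fix $\lambda \in \R^d$, set $v \coloneqq \nabla R(\lambda)$, and write $T = T_\lambda$ and $P = P_\lambda$.
Derivatives of $\chi$ are taken in $\lambda$.

\subsection{Drift and covariance}

The map $T$ preserves order, $T0 = 0$, and $T(g + c) = Tg + c$ for constants $c$.
For $p \in \R^d$, define
\begin{equation*}
  \ell_p(x) \coloneqq p \cdot x + \chi_{\lambda - p}(\omega_x) - \chi_\lambda(\omega_x) \quad \text{and} \quad H(p) \coloneqq R(\lambda - p) - R(\lambda) + p \cdot v.
\end{equation*}
Then $H(p) = \frac 1 2 p \cdot Sp + O(|p|^3)$.
Since $e_\lambda \e^{\ell_p} = e_{\lambda - p}$, we have
\begin{equation}
  \label{eq:planes}
  T \ell_p = \ell_p - p \cdot v + H(p).
\end{equation}

For bounded $g$, \ref{H:smooth} gives $Pg = \lim_{\eps \to 0} \eps^{-1} T(\eps g)$.
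Hence \ref{H:order} yields $P(x, \dn y) \leq e_\lambda(y) K(x, \dn y) / Me_\lambda(x)$, so the exponential moments of $P$ are locally bounded in $\lambda$.
Also $T_{\lambda - p} \, g = T(\ell_p + g) - T \ell_p$, so \ref{H:smooth} shows that $P_\lambda(x, \cdot)$ is locally Lipschitz in $\lambda$ in total variation, uniformly in $x$.

Let $\hat x \coloneqq x - \nabla \chi_\lambda(\omega_x) \in \R^d$ and $\Delta \coloneqq \hat y - \hat x + v$.
Apply \ref{H:smooth} to $g = \ell_p - p \cdot x$ and $g' = 0$, and compare with \eqref{eq:planes} to first order in $p$.
This gives
\begin{equation}
  \label{eq:martingale}
  \int \Delta \, P(x, \dn y) = 0.
\end{equation}
That is, $\hat Y_k + kv$ is a martingale.
Its increments have conditional covariance $\mathsf D(\omega_x) \coloneqq \int \Delta \otimes \Delta \, P(x, \dn y)$.

The types of $(Y_k)$ form a Markov chain, which satisfies Doeblin's condition by \ref{H:mix}.
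It converges exponentially fast, uniformly in its starting point, to an invariant law $\pi$ that is continuous in $\lambda$.
So $D = \int \mathsf D \, \dn \pi$ exists and is continuous in $\lambda$.
Moreover, $\Theta_0 \coloneqq \frac 1 2 \sum_{k \geq 0} P^k(\mathsf D - D)$ is a bounded function of the type, and
\begin{equation}
  \label{eq:Poisson}
  \Theta_0 - P \Theta_0 = \tfrac 1 2 (\mathsf D - D).
\end{equation}

Suppose $p \cdot Dp = 0$ for some $p \neq 0$.
Then for $\pi$-almost every initial type, $p \cdot (\hat Y_m - \hat Y_0 + mv) = 0$ almost surely.
Take two starting points of such a type, with $|x| \leq 1$ and different values of $p \cdot x$.
Their laws at time $m$ are mutually singular, which contradicts \ref{H:mix}.
Thus $D > 0$.

\subsection{Two estimates}

The next two lemmas will replace parabolic regularity, which \eqref{eq:main} may lack.

\begin{lemma}
  \label{lem:coupling}
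  We have $\|P^k(x, \cdot) - P^k(x', \cdot)\|_{\mathrm{TV}} \leq C (1 + |x - x'|) k^{-1/2}$ for all $x, x' \in X$ and $k \geq 1$.
\end{lemma}

\begin{proof}
  This is a version of Mineka's coupling~\cite{Mineka}.
  We may assume $c_0 \leq \frac 1 2$.
  Let $\nu^z$ be the translate of $\nu_\lambda$ by $z \in \G$.
  If $e \in \G$ and $|e| \leq 1$, then \ref{H:mix} gives $P^m(x, \cdot) \geq \frac{c_0}{2}(\nu^x + \nu^{x + e})$.
  So in each block of $m$ steps, with probability $c_0$, the chain jumps according to $\nu^x$ and then adds $e$ on the toss of a fair coin.
  By translation invariance, these coins merely shift the rest of the path.
  Given everything else, $Y_k$ is therefore a fixed point plus $e$ times a $\operatorname{Bin}(j, \frac 1 2)$ variable, where $j \sim \operatorname{Bin}(\lfloor k/m \rfloor, c_0)$.
  Translating its law by $e$ changes it by at most $C \, \mathbb E (1 + j)^{-1/2} \leq C k^{-1/2}$.
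  The triangle inequality now proves the lemma when $\omega_x = \omega_{x'}$.

  In general, use $P^m(x, \cdot) \geq c_0 \nu^x$ for both chains, with the same successful blocks and the same samples from $\nu_\lambda$.
  After a geometric number of blocks their types agree, and their expected distance is at most $|x - x'| + C$.
  We then apply the first case.
\end{proof}

\begin{lemma}
  \label{lem:exp}
  There are $\beta, \eps_0 > 0$ such that $\e^{\pm \beta Tg} \leq P \e^{\pm \beta g}$ whenever $\sup g - \inf g \leq \eps_0$.
\end{lemma}

\begin{proof}
  Fix $x$.
  Subtracting a constant, we may assume that $Pg(x) = 0$ and $|g| \leq \eps_0 \leq 1$.
  Let $\mathsf v \coloneqq P[g^2](x)$.
  By \ref{H:smooth} with $\Lambda = 0$, $|Tg(x)| \leq C \mathsf v$.
  If $\beta \eps_0 \leq 1$, then $P\e^{\pm \beta g}(x) \geq 1 + \beta^2 \mathsf v/4 \geq \e^{\beta^2 \mathsf v / 8}$.
  So we take $\beta = \max\{8C, 1\}$ and $\eps_0 = 1/\beta$.
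\end{proof}

\subsection{Comparison of the matrices}

\begin{proof}[Proof of Proposition~\textup{\ref{prop:DS}}]
  Suppose $M$ is concave.
  Fix $x$, and let $g \coloneqq \ell_p - \ell_p(x)$ and $g_\eps \coloneqq \log(1 + \eps(\e^g - 1))$ for $\eps \in [0, 1]$.
  Then $\e^{Tg_\eps(x)}$ is concave in $\eps$.
  Since $|g_\eps| \leq \min\{|g|, \eps \e^{|g|}\}$, \ref{H:smooth} shows that its derivative at $0$ is $P[\e^g - 1](x)$.
  Hence $\e^{Tg(x)} \leq P\e^g(x)$.
  By \eqref{eq:planes}, this reads $\e^{H(p)} \leq P[\e^{g + p \cdot v}](x)$.
  Expanding to second order in $p$ and using \eqref{eq:martingale}, we find
  \begin{equation*}
    S \leq \mathsf D + P\nabla^2 \chi_\lambda - \nabla^2 \chi_\lambda.
  \end{equation*}
  Integration against $\pi$ gives $S \leq D$.
  The convex case is the same with the inequalities reversed, and a linear map is both concave and convex.
  The claims about $a_v$ and $\kappa_v$ follow from \eqref{eq:kappa}.
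\end{proof}

\section{The position of the front}
\label{sec:position}

We now fix $v \in \Gamma$ and drop it from $\lambda$, $a$, and $\kappa$.
All constants are uniform in $v$.
The change of variables $x \mapsto S^{-1/2} x$ preserves $Z$, $a$, and $\kappa$, and distorts distances by a bounded factor.
So we may assume that
\begin{equation*}
  S = I, \quad a = \frac{\lambda \cdot D \lambda}{|\lambda|^2}, \quad \kappa = \frac{\tr D}{2} + a.
\end{equation*}
Our arguments work with any exponent below $\frac 2 3$ in place of $\frac 3 5$, so constant factors in the constraint $|\xi| \leq n^{3/5}$ are harmless.
Because $v$ is regular, $H(p) > 0$ for all $p \neq 0$.

\subsection{Proof outline}

We remove the exponential decay by writing
\begin{equation*}
  u_n(x) = \exp\big(-\lambda \cdot \xi + \chi_\lambda(\omega_x) + w_n(x)\big) = \e^{nR(\lambda)} e_\lambda(x) \e^{w_n(x)}.
\end{equation*}
Ahead of the front, $w_{n+1} \approx T w_n$.
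On slowly varying functions of $(n, \xi)$, this recursion approximates
\begin{equation}
  \label{eq:HJ}
  \partial_t \psi = \tfrac 1 2 D : \nabla^2 \psi + \tfrac 1 2 |\nabla \psi|^2.
\end{equation}
The front should act as a wall at $\lambda \cdot y = 0$ on which $\psi = -\infty$.
Consider
\begin{equation*}
  \Psi(t, y) \coloneqq a \log(\lambda \cdot y) - \frac{|y|^2}{2t} - \kappa \log t.
\end{equation*}
We have $\partial_t \Psi = \frac{|y|^2}{2t^2} - \frac \kappa t$ and
\begin{equation}
  \label{eq:Psi}
  D : \nabla^2 \Psi = -\frac{a^2 |\lambda|^2}{(\lambda \cdot y)^2} - \frac{\tr D}{t}, \qquad |\nabla \Psi|^2 = \frac{a^2 |\lambda|^2}{(\lambda \cdot y)^2} - \frac{2a}{t} + \frac{|y|^2}{t^2}.
\end{equation}
So $\Psi$ solves \eqref{eq:HJ}.
This is the origin of \eqref{eq:kappa}, and it suggests that $u \asymp Z^a \e^{-Z}$.

We obtain barriers by perturbing the two functions $r^2/2$ and $a \log s$ that make up $\Psi$.
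Given $G_\pm \colon [0, \infty) \to [0, \infty)$, we write
\begin{equation}
  \label{eq:sigma}
  \sigma_\pm(t, \xi) \coloneqq \kappa \log t + t \, G_\pm\Big(\frac{|\xi|}{t}\Big), \quad \zeta_\pm \coloneqq \lambda \cdot \xi + \sigma_\pm, \quad G_\pm^*(r) \coloneqq r G_\pm'(r) - G_\pm(r).
\end{equation}
Thus $|\nabla \sigma_\pm| = G_\pm'$ and $\partial_t \sigma_\pm = \kappa/t - G_\pm^*$.

\begin{lemma}
  \label{lem:key}
  Let $\Lambda \geq 1$ and $\rho_0 > 0$.
  There are constants $c, n_0, \zeta_0 > 0$ and functions $G_\pm$, $h_\pm$, and $V^\pm(n, \xi, \omega)$ with the following properties for $n \geq n_0$.
  \begin{enumerate}[label = \textup{(\roman*)}, itemsep = 1ex, topsep = 1ex]
  \item
    \label{key:G}
    $G_\pm(r) = \frac 1 2 r^2 + O(r^3)$, $G_\pm' \asymp \min\{r, 1\}$, and $G_\pm^* \asymp \min\{r^2, 1\}$.
    Also $G_+' \leq \rho_0$, and $G_-(r) \geq \Lambda r / 2$ for $r \geq \rho_0$.

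  \item
    \label{key:h}
    $h_\pm'$ decreases from $1$ to $0$ on $\R$, and $h_\pm(s) - s$ has a finite limit at $-\infty$.
    As $s \to +\infty$, $h_\pm(s) = a \log s + o(1)$ and $s h_\pm'(s) \to a$.

  \item
    \label{key:V}
    $\log V^\pm = h_\pm(\zeta_\pm) - \zeta_\pm + \chi_\lambda(\omega) + O\big(h_\pm'(\zeta_\pm) + \min\{|\xi|/n, 1\} + n^{-1/6}\big)$.

  \item
    \label{key:ineq}
    For each $x_0 \in \R^d$, the functions $V_n^\pm(x) \coloneqq V^\pm(n, x - nv - x_0, \omega_x)$ satisfy
    \begin{align*}
      M V_n^+ &\leq V_{n+1}^+ && \text{where } \zeta_+ \geq \zeta_0,\\
      M V_n^- &\geq \big(1 + c \, h_-'(\zeta_-)^3 + c \, n^{-7/6}\big) V_{n+1}^- && \text{everywhere}.
    \end{align*}
    Here $\zeta_\pm$ is evaluated at the argument of $V_{n+1}^\pm$.
  \end{enumerate}
\end{lemma}

The proof is in the appendix.
By \ref{key:h} and \ref{key:V},
\begin{equation}
  \label{eq:V-size}
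  V^\pm \asymp E(\zeta_\pm) \quad \text{for} \quad E(s) \coloneqq (1 + s_+)^a \e^{-s_+}.
\end{equation}
We apply the lemma with $\rho_0 = \rho/8$, and with $\Lambda$ so large that $(\Lambda/2 - |\lambda|) \rho \geq 16 C_0$.

\subsection{An upper bound}

We state the comparison for all translates of the barriers, since we need that freedom in Section~\ref{sec:convergence}.

\begin{lemma}
  \label{lem:upper}
  There is $\mu_+ > 0$ with the following property.
  Let $\mu \geq \mu_+$, $x_0 \in \R^d$, and $N + \tau \geq n_0$.
  If $u_n \leq \mu V^+(n + \tau, \xi - x_0, \omega_x)$ on $X$ for $n = N$, then the same holds for all $n \geq N$.
\end{lemma}

\begin{proof}
  Call the barrier $\bar u_n$ and suppose $u_n \leq \bar u_n$.
  Where $\zeta_+ \geq \zeta_0$, we have $u_{n+1} \leq M u_n \leq M \bar u_n \leq \bar u_{n+1}$.
  Elsewhere $u_{n+1} \leq 1 \leq \bar u_{n+1}$ by \eqref{eq:V-size}, if $\mu_+$ is large.
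\end{proof}

Since $Qu \leq Ku$, \ref{U:steep} gives $u_{n_0} \leq \min\{1, C\e^{-\lambda \cdot x - \rho |x|}\}$.
At time $n_0$ we also have $\zeta_+ \leq \lambda \cdot x + \rho_0 |x| + C$.
So Lemma~\ref{lem:upper} applies with a large $\mu$, and
\begin{equation}
  \label{eq:upper}
  u_n \leq C V^+(n, \xi, \omega_x) \quad \text{on } X \text{ for all } n \geq n_0.
\end{equation}

\subsection{A lower bound}

We compare from below in the cone $\m C_n \coloneqq \{x \in X \mid |x - nv| \leq \rho n\}$.

\begin{lemma}
  \label{lem:lower}
  There are $\mu_-, n_1 > 0$ with the following property.
  Let $0 < \mu \leq \mu_-$, $N \geq n_1$, $|\tau| \leq N/2$, and $|x_0| \leq \rho N / 4$.
  If $u_n \geq \mu V^-(n + \tau, \xi - x_0, \omega_x)$ on $\m C_n$ for $n = N$, then the same holds for all $n \geq N$.
\end{lemma}

\begin{proof}
  Call the barrier $\underline u_n$ and assume the inequality at time $n$.
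  Take $x \in \m C_{n+1}$ and let $\xi = x - (n + 1)v$.

  Suppose first that $|\xi| \geq \rho n/2$.
  Then $|\xi - x_0| \geq \rho n/4 \geq \rho_0 (n + 1 + \tau)$.
  Lemma~\ref{lem:key}\ref{key:G} gives $\zeta_- \geq (\Lambda/2 - |\lambda|) \rho n / 4 \geq 4 C_0 n$.
  Hence $\underline u_{n+1}(x) \leq C \e^{-2C_0 n} \leq u_{n+1}(x)$ by \ref{U:pos}.

  Now suppose $|\xi| \leq \rho n/2$.
  By \ref{H:order} and \ref{H:KPP},
  \begin{equation*}
    u_{n+1} \geq Q[\underline u_n \mathbf 1_{\m C_n}] \geq M \underline u_n - K[\underline u_n^{1 + \gamma}] - K[\underline u_n \mathbf 1_{X \setminus \m C_n}].
  \end{equation*}
  Because $\zeta_-$ is Lipschitz, \eqref{eq:V-size} gives $\underline u_n(y) \leq C \e^{C|y - x|} \underline u_{n+1}(x)$.
  Since $K$ has all exponential moments, the last two terms are at most
  \begin{equation*}
    C \big(\mu^\gamma E(\zeta_-)^\gamma + \e^{-n}\big) \underline u_{n+1}(x).
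  \end{equation*}
  Now $E^\gamma \leq C (h_-')^3$.
  So the gain in Lemma~\ref{lem:key}\ref{key:ineq} covers this loss when $\mu_-$ is small and $n_1$ is large.
\end{proof}

By \ref{U:pos}, Lemma~\ref{lem:lower} applies at a fixed large time with a small $\mu$.
Hence
\begin{equation}
  \label{eq:lower}
  u_n \geq c V^-(n, \xi, \omega_x) \quad \text{on } \m C_n \text{ for all large } n.
\end{equation}
Finally, $\zeta_\pm = Z + O(|\xi|^3/n^2)$.
Thus \eqref{eq:V-size}, \eqref{eq:upper}, and \eqref{eq:lower} prove Theorem~\ref{thm:position}\ref{item:bounds}.

\section{Convergence}
\label{sec:convergence}

For $Z \geq 1$, define the logarithmic amplitude
\begin{equation*}
  \m A_n(x) \coloneqq \log u_n(x) - \chi_\lambda(\omega_x) + Z - a \log Z.
\end{equation*}
We know that it is bounded when $|\xi| \leq n^{3/5}$.
We first show that it is nearly constant at the diffusive scale along some sequence of times.
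We then use the barriers to preserve this constant.

\subsection{The diffusive scale}

Let $\kappa' \coloneqq \kappa - a/2 > 0$ and $\m D \coloneqq \{(t, y) \mid t > 0, \ \lambda \cdot y > 0\}$.
For real $N \geq 1$, we assign to the site $(n, x)$ the \emph{location} $(n/N, \xi/\sqrt N)$ and the value
\begin{equation*}
  w_n^N(x) \coloneqq w_n(x) + \kappa' \log N.
\end{equation*}
On compact subsets of $\m D$ we have $w^N = \Psi + \m A + o(1)$, so $w^N$ is locally bounded.

Suppose $(n + 1, x)$ is located in a fixed compact subset of $\m D$.
Let $\tilde w$ be bounded on $X$, uniformly in $N$, and equal to $w_n^N$ within distance $c \sqrt N$ of $x$.
Then
\begin{equation}
  \label{eq:local}
  w_{n+1}^N(x) = T \tilde w(x) + O(N^{-2}).
\end{equation}
To see this, let $\tilde u \coloneqq N^{-\kappa'} \e^{nR(\lambda)} e_\lambda \e^{\tilde w}$.
Then $|u_{n+1} - M \tilde u| \leq K[u_n^{1 + \gamma}] + K|u_n - \tilde u|$.
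Within a small multiple of $\sqrt N$ from $x$, we have $u_n = \tilde u \leq \e^{-c' \sqrt N}$.
The rest of $X$ contributes $O(\e^{-A \sqrt N})$ for every $A$.
Since $K \tilde u \leq C M \tilde u$ and $M \tilde u(x) \geq \e^{-C \sqrt N}$, we obtain \eqref{eq:local}.

\begin{lemma}
  \label{lem:equi}
  Let $N_j \to \infty$, and consider two sequences of sites whose locations tend to the same point of $\m D$.
  Then the difference of their values tends to $0$.
\end{lemma}

\begin{proof}
  Suppose the difference stays away from $0$ along a subsequence.
  Let $B_i$ be the ball of radius $1/i$ about the limit point $(t_0, y_0)$, for $i$ large.
  Along a further subsequence, the supremum and infimum of $w^{N_j}$ over the sites in $B_i$ converge for each $i$.
  As $i \to \infty$, these limits tend monotonically to numbers $\overline m > \underline m$.
  By a diagonal choice, there are sites $(n_j, x_j)$ and $(n_j', x_j')$ whose locations tend to $(t_0, y_0)$ and whose values tend to $\overline m$ and $\underline m$, respectively.

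  Fix $0 < \eps < \frac 1 2 \min\{\overline m - \underline m, \eps_0\}$ and $0 < \eta < \eps$.
  Choose $i$ so that $\underline m - \eta \leq w^{N_j} \leq \overline m + \eta$ in $B_i$ for large $j$.
  Let $\tilde w_n$ be the truncation of $w_n^{N_j}$ to this interval, and set
  \begin{equation*}
    F_n \coloneqq \exp\big(\beta \max\{\tilde w_n - \overline m, -\eps\}\big).
  \end{equation*}
  By \eqref{eq:local}, the monotonicity of $T$, and Lemma~\ref{lem:exp}, we have $F_{n+1} \leq P F_n + O(N_j^{-2})$ at sites in $B_{2i}$.

  Start the chain at $Y_0 = x_j$, and follow the sites $(n_j - k, Y_k)$ back to time $m_j \coloneqq \lfloor (t_0 - \theta) N_j \rfloor$, where $\theta > 0$ is small.
  Call the endpoint $Y$.
  By \eqref{eq:martingale} and Doob's inequality, the path leaves $B_{2i}$ with probability at most $C \theta i^2 + o(1)$.
  Optional stopping gives $1 \leq \mathbb E F_{m_j}(Y) + C \theta i^2 + o(1)$.
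  Since $F \leq \e^{\beta \eta}$, it follows that
  \begin{equation*}
    (1 - \e^{-\beta \eps}) \, \mathbb P\big[\tilde w_{m_j}(Y) \leq \overline m - \eps\big] \leq \e^{\beta \eta} - 1 + C \theta i^2 + o(1).
  \end{equation*}
  Choosing first $\eta$ and then $\theta$ small, we make this probability less than $\frac 1 4$.
  The other sign in Lemma~\ref{lem:exp} similarly gives $\mathbb P[\tilde w_{m_j}(Y') \geq \underline m + \eps] < \frac 1 4$, where $Y'$ is the endpoint of the chain from $(n_j', x_j')$.
  So the laws of $Y$ and $Y'$ differ by at least $\frac 1 2$ on the set $\{\tilde w_{m_j} > \overline m - \eps\}$.

  However, the later chain reaches the starting time of the earlier one after $o(N_j)$ steps.
  Their expected distance is then $o(\sqrt{N_j})$, and about $\theta N_j$ steps remain.
  By Lemma~\ref{lem:coupling}, the two laws are within $o(1)$ in total variation.
  This is a contradiction.
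\end{proof}

By the Arzel\`a--Ascoli argument, each sequence $N_j \to \infty$ has a subsequence along which $w^{N_j}$ converges, locally uniformly in the location and uniformly in the type, to a continuous function $\psi$ on $\m D$.
Let $\m S$ be the set of these limits.
They satisfy $|\psi - \Psi| \leq C$ and have a common local modulus of continuity.
Also $\m S$ is closed, by a diagonal argument, and hence compact.
Replacing $N_j$ by $\theta N_j$ shows that $\m S$ is invariant under
\begin{equation}
  \label{eq:scaling}
  \psi \mapsto \psi(\theta t, \sqrt \theta y) + \kappa' \log \theta,
\end{equation}
a map which fixes $\Psi$.

Each $\psi \in \m S$ is a viscosity subsolution of \eqref{eq:HJ}.
Indeed, suppose $\psi - \varphi$ has a strict maximum over a small ball $B$ at its center, with $\varphi \in C_c^\infty$.
Let $\phi(t, \xi) \coloneqq \varphi(t/N, \xi/\sqrt N)$, and let $[\phi] = \phi + O(N^{-1/2})$ be the corrected function in \eqref{eq:lift}.
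Let $s_N$ be the supremum of $w^N - [\phi]$ over the sites in $B$, and choose a site $(n + 1, x)$ that attains it to within $N^{-2}$.
Its location tends to the center.
Apply \eqref{eq:local} with $\tilde w = w_n^N$ in $B$ and $\tilde w = [\phi]_n + s_N$ elsewhere.
Since $T$ preserves order,
\begin{equation*}
  [\phi]_{n+1}(x) - T[\phi]_n(x) \leq O(N^{-2}).
\end{equation*}
By Lemma~\ref{lem:consistency}, the left side is $N^{-1}\big(\partial_t \varphi - \frac 1 2 D : \nabla^2 \varphi - \frac 1 2 |\nabla \varphi|^2\big) + O(N^{-3/2})$.
This gives the subsolution inequality.

\begin{lemma}
  \label{lem:constant}
  There is a constant $\alpha$ such that $\Psi + \alpha \in \m S$.
\end{lemma}

\begin{proof}
  Let $\alpha$ be the supremum of $\psi - \Psi$ over $\m S \times \m D$.
  The function $\Upsilon \coloneqq -\Psi - \kappa' \log t$ depends only on $y/\sqrt t$, and it tends to $+\infty$ as $y/\sqrt t$ leaves the compact subsets of the open half-space.
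  Let $\eps \in (0, \frac 1 2)$.
  By compactness and \eqref{eq:scaling}, $\psi - \Psi - \eps \Upsilon$ attains its maximum over $\m S \times \m D$ at some $\psi_\eps$ and some point $(1, y_\eps)$.
  We test \eqref{eq:HJ} there with $\Psi + \eps \Upsilon = (1 - \eps) \Psi - \eps \kappa' \log t$.
  As $\Psi$ is a solution, we find
  \begin{equation*}
    \tfrac 1 2 \eps (1 - \eps) |\nabla \Psi(1, y_\eps)|^2 - \eps \kappa' \leq 0.
  \end{equation*}
  By \eqref{eq:Psi}, the points $y_\eps$ remain in a compact subset of the open half-space.
  Letting $\eps \to 0$, we obtain $\psi \in \m S$ such that $\psi - \Psi$ attains the value $\alpha$ at time $1$.

  If $kD \geq I$, then $F \coloneqq \e^{k(\psi - \Psi)}$ is a viscosity subsolution of the linear equation
  \begin{equation*}
    \partial_t F = \tfrac 1 2 D : \nabla^2 F + \nabla \Psi \cdot \nabla F \quad \text{in } \m D.
  \end{equation*}
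  This equation is uniformly parabolic with smooth coefficients.
  By the strong maximum principle~\cite{DaLio}, a subsolution that attains its maximum at an interior point is constant up to that time.
  So $\psi = \Psi + \alpha$ for $t \leq 1$, and we let $\theta \to 0$ in \eqref{eq:scaling}.
\end{proof}

\subsection{The phase}

For integer $N$, let $\m K_{N, L}$ be the set of $x$ such that $\xi = x - Nv$ satisfies $|\xi| \leq L \sqrt N$ and $\lambda \cdot \xi \geq \sqrt N / L$.

\begin{lemma}
  \label{lem:stability}
  There is $C_1 > 0$ such that for each $\eps \in (0, \frac 1 4)$ there are $L$ and $N_0$ with the following property.
  Suppose $N \geq N_0$ and $|\m A_N - \alpha| \leq \eps$ on $\m K_{N, L}$ for some constant $\alpha$.
  Then $|\m A_n(x) - \alpha| \leq 2 C_1 \eps$ whenever $|\xi| \leq n^{3/5}$ and $\min\{n, Z\}$ exceeds a threshold depending only on $N$ and $\eps$.
\end{lemma}

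\begin{proof}
  Note that $|\alpha| \leq C$, since $\m A$ is bounded.
  Let $\tau \coloneqq \lceil \eps N \rceil$ and $z_0 \coloneqq \eps \sqrt N$.
  We translate the barriers in time and space:
  \begin{equation*}
    u_n^\pm(x) \coloneqq \e^{\alpha \pm C_1 \eps \pm z_0} \, V^\pm\Big(n \pm \tau, \ \xi \pm z_0 \frac{\lambda}{|\lambda|^2}, \ \omega_x\Big).
  \end{equation*}
  We claim that $u_N \leq u_N^+$ on $X$ and $u_N \geq u_N^-$ on $\m C_N$.

  Fix a sign and write $h = h_\pm$.
  Let $\sigma, \zeta$ be the values of $\sigma_\pm, \zeta_\pm$ at $(N, \xi)$, and let $\tilde \sigma, \tilde \zeta$ be their values at the translated point.
  Put $\Sigma \coloneqq \pm(\sigma - \tilde \sigma)$, so that $\tilde \zeta = \zeta \pm (z_0 - \Sigma)$.
  Let $y \coloneqq \min\{|\xi|/\sqrt N, \sqrt N\}$.
  By Lemma~\ref{lem:key}\ref{key:G}, the time shift contributes between $\eps(c y^2 - C)$ and $C \eps y^2$ to $\Sigma$, and the space shift contributes $O(\eps (y + 1))$.
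  Hence
  \begin{equation}
    \label{eq:Sigma}
    \eps(c y^2 - C) \leq \Sigma \leq C \eps (y^2 + 1).
  \end{equation}
  Up to the bounded errors in Lemma~\ref{lem:key}\ref{key:V},
  \begin{equation*}
    \log \frac{u_N^\pm}{V^\pm(N, \xi, \omega_x)} = \alpha \pm (C_1 \eps + \m G), \quad \text{where } \m G \coloneqq \Sigma + \int_0^{z_0 - \Sigma} h'(\zeta \pm s) \, \dn s.
  \end{equation*}
  Since $0 < h' < 1$, the gain $\m G$ is increasing in $\Sigma$.
  Using also that $h'$ decreases, we get
  \begin{equation}
    \label{eq:gain}
    \m G \geq \min\{\Sigma, z_0\} \quad \text{and} \quad \m G \geq h(\zeta + z_0) - h(\zeta) - C \eps.
  \end{equation}
  By \eqref{eq:upper} and \eqref{eq:lower}, the claim holds wherever $\m G \geq C_2$, for a constant $C_2$ independent of $\eps$, $L$, and $N$.
  We consider three regions.

  If $|\xi| \geq L \sqrt N$, then \eqref{eq:Sigma} and the first bound in \eqref{eq:gain} give $\m G \geq C_2$ for large $L$ and $N$.

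  If $|\xi| \leq L \sqrt N$ and $\lambda \cdot \xi \leq \sqrt N / L$, then $\zeta \leq 2 \sqrt N / L$ for large $N$.
  As $h$ is concave, the second bound gives $\m G \geq a \log(1 + \eps L / 2) - C$.
  This exceeds $C_2$ for large $L$, which we now fix.

  Finally, let $x \in \m K_{N, L}$.
  Here $\Sigma$ is bounded and $\zeta \geq \sqrt N / L$.
  If $\tilde \zeta \leq N^{1/4}$, the sign must be negative, and $\m G = \Sigma + h(\zeta) - h(\tilde \zeta) \geq C_2$ for large $N$.
  Otherwise the errors in Lemma~\ref{lem:key}\ref{key:V} are $o(1)$ at both points.
  Our hypothesis then reads $|\log(u_N / V^\pm) - \alpha| \leq \eps + o(1)$.
  Since $\m G \geq -C \eps$, the claim follows with $C_1 = C + 2$.

  For large $N$, Lemmas~\ref{lem:upper} and \ref{lem:lower} now give $u_n^- \leq u_n \leq u_n^+$ on $\m C_n$ for all $n \geq N$.
  Keep $N$ fixed and let $\min\{n, Z\} \to \infty$ with $|\xi| \leq n^{3/5}$.
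  At the translated point, $\zeta_\pm = Z \pm z_0 + o(1)$.
  Therefore
  \begin{equation*}
    \log u_n^\pm = \alpha \pm C_1 \eps + \chi_\lambda(\omega_x) + a \log Z - Z + o(1). \qedhere
  \end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:position}\ref{item:tail}}]
  Fix $v_0 \in \Gamma$ and let $\alpha(v_0)$ be given by Lemma~\ref{lem:constant}.
  Take $\eps$, $L$, and $N_0$ as in Lemma~\ref{lem:stability}.
  There is an integer $N \geq N_0$ with $|\m A_N - \alpha(v_0)| \leq \eps/2$ on $\m K_{N, 2L}$.
  With this $N$ fixed, $\m A_N$ and $\m K_{N, L}$ depend continuously on $v$.
  So the hypothesis of Lemma~\ref{lem:stability} holds for all $v$ in a neighborhood of $v_0$, with the same constant $\alpha(v_0)$.
  Taking $v = v_0$ and $\eps \to 0$ shows that $\m A_n \to \alpha(v_0)$.
  The conclusion for nearby $v$ then gives $|\alpha(v) - \alpha(v_0)| \leq 2 C_1 \eps$, so $\alpha$ is continuous.
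  Finitely many such neighborhoods cover $\Gamma$, so the convergence is uniform.
\end{proof}

\subsection{The traveling wave}

We now assume \ref{H:sub}.
We pass from the tail to the full profile by the classical comparison of ratios for subhomogeneous maps.

Fix two admissible solutions, which may coincide.
A \emph{track} consists of one of them and a sequence $(n_j, x_j, v_j) \in \mathbb N \times \G \times \Gamma$ with $n_j \to \infty$.
Its \emph{values} are the functions $f_j \coloneqq u_{n_j}(x_j, \cdot)$ on $\Omega$.
It \emph{tends to} $(v, s) \in \Gamma \times \R$ if
\begin{equation*}
  v_j \to v, \quad |x_j - n_j v_j| = O(n_j^{3/5}), \quad \text{and} \quad Z_{v_j}(n_j, x_j) - \alpha(v_j) \to s.
\end{equation*}
It is \emph{deep} if $u \geq c_1$ on space-time balls about $(n_j, x_j)$ whose radii tend to infinity.
Here $c_1 > 0$ is a small fixed constant.

\begin{lemma}
  \label{lem:tracks}
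  Suppose two tracks tend to $(v, s)$ and $(v, s')$ with $s \geq s'$, or that both are deep.
  Then their values satisfy $\limsup_j \sup_\Omega f_j / f_j' \leq 1$.
\end{lemma}

\begin{proof}
  Fix $v$.
  Let $m(s)$ be the supremum of $\limsup_j \sup_\Omega \log (f_j/f_j')$ over all pairs of the first kind with the given $s$.
  By Theorem~\ref{thm:position}\ref{item:bounds}, $m_* \coloneqq \sup_s m(s)$ is finite.
  Also $\limsup_{s \to \infty} m(s) \leq 0$.
  Indeed, when $s'$ is large this follows from Theorem~\ref{thm:position}\ref{item:tail}, because $s^a \e^{-s}$ is eventually decreasing.
  When $s'$ is bounded above, it follows from Theorem~\ref{thm:position}\ref{item:bounds}.

  Suppose $m_* > 0$, and choose $s_0$ so that $m(s) \leq m_*/2$ for $s \geq s_0$.
  Take a pair with $s \leq s_0$, belonging to solutions $u$ and $u'$.
  If $z_j \to z$ in $\G$, the shift $(n_j, x_j) \mapsto (n_j - 1, x_j + z_j)$ of both tracks adds $\lambda \cdot (z + v)$ to both $s$ and $s'$.
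  Hence
  \begin{equation*}
    \e^{-m_*} u_{n_j - 1}(x_j + z, \omega) \leq u'_{n_j' - 1}(x_j' + z, \omega) + o(1)
  \end{equation*}
  uniformly for bounded $z$ and all $\omega$.
  We apply $Q$.
  By \ref{H:order}, distant points contribute arbitrarily little.
  Moreover, $f_j$ is eventually bounded below by a constant depending only on $s_0$.
  So \ref{H:sub} yields
  \begin{equation*}
    (1 + \eta) \e^{-m_*} f_j \leq f_j' + o(1),
  \end{equation*}
  with $\eta > 0$ depending only on $m_*$ and $s_0$.
  Thus $m(s) \leq m_* - \log(1 + \eta)$ for all $s \leq s_0$, which contradicts the definition of $m_*$.

  For deep tracks the ratios are at most $1/c_1$, the values are at least $c_1$, and shifted tracks remain deep.
  So the same argument applies.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:wave}}]
  We first check that some track tends to each $(v, s)$.
  Take $v_j = v$, and choose $x_j \in \G$ within bounded distance of $n_j v - \kappa (\log n_j) \lambda / |\lambda|^2$.
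  Then $Z$ is bounded.
  So the set of limits $s$ of tracks with $v_j = v$ and $|x_j - n_j v| = o(\sqrt{n_j})$ is nonempty.
  It is also closed, and invariant under the group $\lambda \cdot \G$.
  We are done if this group is dense.

  Otherwise $\lambda \cdot \G = \varpi \Z$, and it suffices to show that $\kappa \log n - n \lambda \cdot v$ has every residue modulo $\varpi$ as a limit point.
  Given $\eps > 0$, choose $k \geq 1$ with $k \lambda \cdot v$ within $\eps$ of $\varpi \Z$.
  Along the multiples of $k$, our sequence is congruent to one whose increments are eventually at most $2 \eps$ in size.
  The latter is unbounded because $\kappa > 0$.
  This proves the claim.

  Now apply Lemma~\ref{lem:tracks} to pairs of tracks and to their subsequences.
  The values of all tracks tending to $(v, s)$ converge uniformly on $\Omega$ to one limit $U_v(s, \cdot)$.
  It is the same for both solutions, and it is nonincreasing in $s$.
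  Likewise, all deep tracks have a common limit $u_* \geq c_1$.
  By Theorem~\ref{thm:position}\ref{item:bounds}, a track with $|x_j - n_j v_j| = O(n_j^{3/5})$ and $Z \to -\infty$ is deep.
  Diagonal arguments then show that $U$ is continuous in $(v, s)$, and that $U_v(s, \cdot) \to u_*$ as $s \to -\infty$, uniformly in $v$.
  The behavior at $+\infty$ follows from Theorem~\ref{thm:position}\ref{item:tail}.

  Passing to the limit in $u_{n_j} = Q[u_{n_j - 1}]$ along a track, we obtain
  \begin{equation*}
    U_v(s, \omega) = Q\big[y \mapsto U_v(s + \lambda \cdot (y + v), \omega_y)\big](0, \omega),
  \end{equation*}
  and similarly $Q u_* = u_*$.
  So $U_v$ is a traveling wave.

  Finally, take any sequence $(n_j, x_j, v_j)$ with $n_j \to \infty$ and $|x_j - n_j v_j| \leq n_j^{3/5}$.
  Along a subsequence, $v_j$ converges and $Z - \alpha(v_j)$ converges in $[-\infty, \infty]$.
  In each of the three cases, $f_j - U_{v_j}(Z - \alpha(v_j), \cdot) \to 0$ uniformly.
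\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:global}}]
  We use the original coordinates.
  Since $nv$ is a nearest point, $\xi$ is parallel to $\lambda_v$ and $\lambda_v \cdot \xi = |\lambda_v| d_n(x)$.
  Where $|d_n| \leq n^{1/4}$, the quadratic term in $Z$ is $o(1)$ and Theorem~\ref{thm:wave} applies.
  Where $d_n \geq n^{1/4}$, both $u_n$ and $U_v$ tend to $0$, by \eqref{eq:upper}.
  It remains to show that $u_n \geq c_1$ wherever $d_n \leq -\frac 1 2 n^{1/4}$, for then every track in $\{d_n \leq -n^{1/4}\}$ is deep.

  For small $\delta > 0$, we have $\zeta_- \leq 0$ when $-\delta n \leq d_n \leq -\frac 1 2 n^{1/4}$.
  So $u_n \geq c$ in this shell, by \eqref{eq:lower}.
  If $d_n(x) \leq -\delta n$, draw any line through $x/n$.
  We can write $x/n = \theta v_1 + (1 - \theta) v_2$, where $v_1, v_2 \in \m W$ lie at distance $\delta/2$ from $\partial \m W$ and $\theta$ is bounded away from $0$ and $1$.
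  Let $k \coloneqq \lfloor \theta n \rfloor$, and take $z \in \G$ with $z = k v_1 + O(1)$.
  The bound in the shell gives $u_k \geq c \, u_0(\cdot - z)$.
  Since \ref{H:sub} implies $Q[cu] \geq c \, Q[u]$, we get $u_n(x) \geq c \, u_{n-k}(x - z)$.
  But $x - z = (n - k) v_2 + O(1)$ lies in the shell at time $n - k$.
  So $u_n(x) \geq c^2$, and we may assume $c_1 \leq c^2$.
\end{proof}

\section{Examples}
\label{sec:examples}

\subsection{Linear leading edges}

Suppose $M$ is a kernel satisfying \ref{H:exp}.
Then $T_\lambda g = \log P_\lambda \e^g$ for $P_\lambda(x, \dn y) = e_\lambda(y) M(x, \dn y) / M e_\lambda(x)$.
The derivative of $T_\lambda$ at $g$ in a direction $\dot g$ differs from $P_\lambda \dot g$ by
\begin{equation*}
  \frac{P_\lambda[(\e^g - 1) \dot g] - P_\lambda[\e^g - 1] \, P_\lambda \dot g}{P_\lambda \e^g}.
\end{equation*}
Jensen's inequality bounds the denominator below, and $|\e^g - 1| \leq |g| \e^{B + \Lambda |y - x|}$.
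So the Cauchy--Schwarz inequality gives \ref{H:smooth}.

Now let $Q$ be the time-one map of $\partial_t u = \m L u + f$ in one of these settings:
\begin{enumerate}[label = \textup{(\alph*)}, itemsep = 0.5ex, topsep = 1ex]
\item Equation \eqref{eq:nonlocal} on $\R^d$, where the probability measure $J$ has compact support and dominates a positive multiple of Lebesgue measure near $0$.
  Here $\Omega$ is a point.
\item $\m L$ is the discrete Laplacian on $\Z^d$, and $f(x, u)$ is periodic in $x$.
  Here $\G$ is identified with the period lattice, and $\Omega$ is a cell.
\item $\m L = \nabla \cdot (A \nabla) + b \cdot \nabla$ is uniformly elliptic, and $A$, $b$, and $f$ are smooth and $1$-periodic in $t$ and $x$.
  Here $\G = \Z^d$ and $\Omega = [0, 1)^d$.
\end{enumerate}
We assume that $f$ is Lipschitz in $u$ and vanishes at $u = 0, 1$.
We also assume that $f_0 \coloneqq \partial_u f|_{u = 0} > 0$, that $f \geq 0$, and that $0 \leq f_0 u - f \leq C u^{1 + \gamma}$.

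Let $M$ be the time-one map of $\m L + f_0$.
The comparison principle gives \ref{H:order} with $K = CM$.
Duhamel's formula and Jensen's inequality give \ref{H:KPP}.
In (a), \ref{H:exp} holds with $R(\lambda) = \int \e^{\lambda \cdot y} J(\dn y) - 1 + f_0$.
In (b) and (c), it follows from the Perron--Frobenius and Krein--Rutman theorems and analytic perturbation of a simple eigenvalue.

In each setting, the time-one kernel of $\m L$ dominates a positive multiple of the uniform measure on the ball of any given radius about the starting point.
In (c), this and the exponential moments follow from Aronson's Gaussian bounds~\cite{Aronson}.
This lower bound gives \ref{H:mix} and the superlinearity of $R$.
By iteration, it also gives \ref{U:pos} for all data of positive mass.
Finally, $\nabla^2 R = D > 0$ by Proposition~\ref{prop:DS}.
So Theorem~\ref{thm:position} holds on all of $\partial \m W$, with $\kappa = \frac{d+2}{2}$.

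If $f/u$ is strictly decreasing in $u$, then \ref{H:sub} holds too.
Let $u'$ be the solution with data $\theta u_0$.
Then $u' - \theta u$ solves a linear equation with a bounded potential and the source $f(\theta u) - \theta f(u) \geq 0$.
If $u(1, x) \geq \eps$, then for each $s \in [0, 1]$ the transition kernel of $\m L$ from $(1, x)$ to time $s$ gives mass at least $c \eps$ to $\{u(s, \cdot) \geq c \eps\}$.
The source is bounded below on this set, so Duhamel's formula gives \ref{H:sub}.
Thus Corollary~\ref{cor:global} applies.

\begin{remark}
  When $\Omega$ is a point, the proof of Theorem~\ref{thm:position}\ref{item:bounds} uses \ref{H:mix} only through $D > 0$.
  It therefore covers every regular equation in the sense of~\cite{Graham} with step data, even when $J$ is singular.
  To check \ref{U:pos}, note that $u(n, x)$ is at least the probability that the walk generated by $J$ exceeds $x$ at time $n$.
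  If $J(\R_+) > 0$, this walk attains any speed at exponential cost.
  Otherwise the front has negative speed, and the walk stays at $0$ with probability at least $\e^{-n}$.
\end{remark}

\subsection{Two sexes}

\begin{proof}[Proof of Proposition~\textup{\ref{prop:two-sex}}]
  Let $Mu$ be $r$ times the power mean in \eqref{eq:two-sex}.
  For $q \geq 1$ and for $q < 0$, this mean is nondecreasing and Lipschitz on $[0, \infty)^2$.
  Also $rs - Cs^2 \leq F(s) \leq rs$, and $F(s)/s$ is strictly decreasing.
  So \ref{H:order}, \ref{H:KPP}, and \ref{H:sub} hold with $Ku = C(J_+ + J_-) \ast u$.
  The bound $Qu \geq \min\{J_+, J_-\} \ast u$ gives \ref{U:pos}.
  We have \ref{H:exp} with
  \begin{equation*}
    R(\lambda) = \log r + \tfrac 1 2 |\lambda|^2 + q^{-1} \log \cosh(q \, b \cdot \lambda).
  \end{equation*}
  Thus $R$ is superlinear and $S = I + q \varsigma \, b \otimes b > 0$.

  Let $P^\pm$ be the Gaussian walks with mean step $-(\lambda \pm b)$ and identity covariance.
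  Set $T^\pm g \coloneqq \log P^\pm \e^g$ and $\theta_\pm \coloneqq \e^{\pm q b \cdot \lambda} / (2 \cosh(q \, b \cdot \lambda))$.
  Then
  \begin{equation*}
    T_\lambda g = q^{-1} \log\big(\theta_+ \e^{q T^+ g} + \theta_- \e^{q T^- g}\big).
  \end{equation*}
  As a function of $(T^+ g, T^- g)$, the right side has bounded Hessian, and its gradient at $0$ is $(\theta_+, \theta_-)$.
  So the linear case gives \ref{H:smooth} with $P_\lambda = \theta_+ P^+ + \theta_- P^-$.
  This kernel satisfies \ref{H:mix}, and $D = I + 4 \theta_+ \theta_- b \otimes b = I + \varsigma \, b \otimes b$.
  We conclude by substituting in \eqref{eq:kappa}.
\end{proof}

\appendix
\section{The barriers}

Here we prove Lemma~\ref{lem:key}.
We keep the notation of Sections~\ref{sec:walk} and \ref{sec:position}, so $S = I$.

\subsection{A consistency estimate}

Let $\Theta \coloneqq \Theta_0 + \frac 1 2 \nabla \chi_\lambda \otimes \nabla \chi_\lambda$.
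Given a function $\phi(t, \xi)$, we define a function on $X$ by
\begin{equation}
  \label{eq:lift}
  [\phi]_n(x) \coloneqq \phi + \chi_{\lambda - \nabla \phi}(\omega_x) - \chi_\lambda(\omega_x) + \Theta(\omega_x) : \nabla^2 \phi,
\end{equation}
where $\phi$ and its derivatives are evaluated at $(n, x - nv)$.
Let
\begin{equation*}
  \m N \phi \coloneqq \partial_t \phi - \tfrac 1 2 D : \nabla^2 \phi - H(\nabla \phi).
\end{equation*}

\begin{lemma}
  \label{lem:consistency}
  Fix $x \in X$, and let $t = n + 1$ and $\xi = x - tv$.
  Suppose $\phi \in C^{2,1}_{\mathrm{loc}}$ satisfies $|\nabla \phi|, |\nabla^2 \phi| \leq \Lambda'$ on $[n, n + 1] \times \R^d$.
  Suppose also that at each point $(t', \xi')$ of this slab, with $\varrho \coloneqq 1 + |\xi' - \xi|$,
  \begin{equation*}
    |\nabla^2 \phi| \leq b_2 \varrho^3 \quad \text{and} \quad |\nabla^3 \phi| + |\partial_t \nabla \phi| + |\partial_t \nabla^2 \phi| + |\partial_t^2 \phi| \leq b_3 \varrho^3,
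  \end{equation*}
  where $b_2, b_3 \leq \Lambda'$.
  Let $b_1 \coloneqq |\nabla \phi(t, \xi)|$.
  Then
  \begin{equation*}
    \big|[\phi]_{n+1}(x) - T[\phi]_n(x) - \m N \phi(t, \xi)\big| \leq C(\Lambda') \big(b_1 b_2 + b_2^2 + b_3\big).
  \end{equation*}
\end{lemma}

\begin{proof}
  Write $\mathsf e \coloneqq b_1 b_2 + b_2^2 + b_3$.
  At $(t, \xi)$, let $p \coloneqq \nabla \phi$, $\mathsf A \coloneqq \nabla^2 \phi$, and $\mathsf c \coloneqq \phi - \partial_t \phi + p \cdot v$.
  For $y \in X$, we have $y - nv = \xi + z$ with $z \coloneqq y - x + v$.
  Taylor's formula for $\phi$, $\nabla \phi$, $\nabla^2 \phi$, and $\chi$ gives
  \begin{equation*}
    [\phi]_n(y) = \mathsf c + \big(\ell_p(y) - p \cdot x\big) + \mathsf q(y) + O\big(\mathsf e (1 + |z|)^{10}\big),
  \end{equation*}
  where
  \begin{align*}
    \mathsf q(y) &\coloneqq \tfrac 1 2 z \cdot \mathsf A z - \nabla \chi_\lambda(\omega_y) \cdot \mathsf A z + \Theta(\omega_y) : \mathsf A\\
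    &\phantom{:}= \tfrac 1 2 \mathsf A : \big(\Delta - \nabla \chi_\lambda(\omega_x)\big)^{\otimes 2} + \Theta_0(\omega_y) : \mathsf A.
  \end{align*}
  By \eqref{eq:martingale} and \eqref{eq:Poisson}, $P \mathsf q(x) = \frac 1 2 D : \mathsf A + \Theta(\omega_x) : \mathsf A$.

  We apply \ref{H:smooth} to $g = [\phi]_n - \mathsf c$ and $g' = \ell_p - p \cdot x$.
  Both are bounded by $C(1 + |y - x|)$.
  Also $\|g'\| \leq C b_1$ and $\|g - g'\| \leq C(b_2 + b_3)$.
  Using \eqref{eq:planes}, we obtain
  \begin{equation*}
    T[\phi]_n(x) = \mathsf c + \chi_{\lambda - p}(\omega_x) - \chi_\lambda(\omega_x) - p \cdot v + H(p) + P\mathsf q(x) + O(\mathsf e).
  \end{equation*}
  The right side is $[\phi]_{n+1}(x) - \m N \phi(t, \xi) + O(\mathsf e)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:key}}

We will choose $\delta \in (0, \frac 1 6)$ small, then $A, L \geq 1/\delta$ large, and finally $n_0$.
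The constants in $C$ and $O(\cdot)$ may depend on $\Lambda$, but not on $\delta$, $A$, or $L$.
Those in $C_*$ and $O_*(\cdot)$ may depend on all of them.

\medskip
\emph{The functions $G_\pm$.}
Let $G_\pm(0) = 0$ and
\begin{equation*}
  G_+'(r) \coloneqq \frac{1 - \e^{-Ar}}{A}, \qquad G_-'(r) \coloneqq \Lambda \tanh \frac{r + Ar^2}{\Lambda}.
\end{equation*}
Then \ref{key:G} holds for large $A$.
We suppress the sign, write $g \coloneqq G'(r)$, and let $r(g)$ be the inverse function.
Then $G^* = \int_0^g r(s) \, \dn s$.
In particular, $\sup G^* \to 0$ as $A \to \infty$.

We claim that $\pm(r - g) \geq g^2/(2\delta)$ when $g \leq \delta$.
For the upper sign, $g \leq 1/A \leq \delta$ always, and $r \geq g + Ag^2/2$.
For the lower sign, the claim is clear if $r \leq g/2$.
Otherwise $r + Ar^2 \leq g + g^3$ gives $g - r \geq (A/4 - 1) g^2$, which suffices for large $A$.
Integrating, we obtain the first of the bounds
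\begin{equation}
  \label{eq:G-margin}
  \pm\big(G^* - \tfrac 1 2 g^2\big) \geq \frac{g^3}{6 \delta} \quad \text{and} \quad G^* \leq g^2 \qquad \text{when } g \leq \delta.
\end{equation}
The second follows from the first for $G_-$, and from $\e^{-Ar} \geq 1 - Ar$ for $G_+$.

\medskip
\emph{The functions $h_\pm$.}
Let $k = h'$ solve
\begin{equation*}
  a k' = -k^2 (1 - k) \Big(1 \pm \frac{Lk}{1 + Lk}\Big), \quad k(0) = \tfrac 1 2.
\end{equation*}
Then $k \to 1$ exponentially fast at $-\infty$.
Since $(1/k)' = 1/a + O_*(k)$, we have $k(s) = a/s + O_*(s^{-2} \log s)$ at $+\infty$.
So a suitable primitive $h$ satisfies \ref{key:h}, and $|s k - a| \leq C_* k^{1/2}$ when $k \leq \delta$.
The equation also gives
\begin{equation}
  \label{eq:h-bounds}
  |h''| \leq C k^2, \quad |h'''| \leq C k |h''|, \quad \text{and} \quad |h_-''| \leq C/L.
\end{equation}
When $k \leq \delta$ we have $\frac{Lk}{1 + Lk} \geq \frac{k}{2\delta}$, and hence
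\begin{equation}
  \label{eq:h-margin}
  \mp(a h'' + k^2) \geq \frac{k^3}{4\delta}.
\end{equation}

\medskip
\emph{The residual.}
With $\sigma$ and $\zeta$ as in \eqref{eq:sigma}, let
\begin{equation*}
  \phi \coloneqq h(\zeta) - \sigma \quad \text{and} \quad \m R \coloneqq [\phi]_{n+1}(x) - T[\phi]_n(x).
\end{equation*}
From now on $r = |\xi|/t$, $g = G'(r)$, and $k = h'(\zeta)$.
Then $\nabla \sigma = g \xi / |\xi|$, and
\begin{equation}
  \label{eq:phi-derivatives}
  \begin{gathered}
    \partial_t \phi = (1 - k)\Big(G^* - \frac \kappa t\Big), \qquad \nabla \phi = k \lambda - (1 - k) \nabla \sigma,\\
    \nabla^2 \phi = h'' (\lambda + \nabla \sigma)^{\otimes 2} - (1 - k) \nabla^2 \sigma.
  \end{gathered}
\end{equation}
Direct differentiation shows that $t \nabla^2 \sigma = I + O_*(g)$ and
\begin{equation*}
  |\nabla^3 \sigma| + |\partial_t \nabla \sigma| + |\partial_t \nabla^2 \sigma| + |\partial_t^2 \sigma| \leq C_* t^{-1} (g + t^{-1}).
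\end{equation*}
For large $t$, the first derivatives of $\zeta$ are bounded by $C$.
Therefore $|\nabla^2 \phi| \leq C|h''| + C_*/t$ and
\begin{equation}
  \label{eq:third}
  |\nabla^3 \phi| + |\partial_t \nabla \phi| + |\partial_t \nabla^2 \phi| + |\partial_t^2 \phi| \leq C\big(|h'''| + |h''| G^*\big) + C_* t^{-1} (k + g + t^{-1}).
\end{equation}
These bounds vary slowly.
By \eqref{eq:h-bounds}, $1/k \geq 1$ is Lipschitz, so $k$ grows by at most a factor $C \varrho$ between $(t, \xi)$ and $(t', \xi')$.
Also $g$ and $G^*$ change by at most $C_* \varrho / t$.

\medskip
\emph{Small slopes.}
Suppose $k, g \leq \delta$ at $(t, \xi)$.
Then Lemma~\ref{lem:consistency} applies with $\Lambda' = C$ and
\begin{equation*}
  b_1 \leq C(k + g), \quad b_2 = Ck^2 + C_* t^{-1}, \quad b_3 = C(k^3 + k^2 g^2) + C_* t^{-1}(k + g + t^{-1}).
\end{equation*}
We write $\approx$ for equality up to an error
\begin{equation*}
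  O(k^3 + g^3) + O_*\big(t^{-1}(g + k^{1/2} + k \log t + t^{-1})\big).
\end{equation*}
Thus $\m R \approx \m N \phi$.
By \eqref{eq:phi-derivatives},
\begin{equation*}
  \partial_t \phi \approx G^* - \frac \kappa t, \quad D : \nabla^2 \phi \approx a |\lambda|^2 h'' - \frac{\tr D}{t}, \quad H(\nabla \phi) \approx \frac{k^2 |\lambda|^2 + g^2}{2} - k \lambda \cdot \nabla \sigma.
\end{equation*}
For the last term we use $\lambda \cdot \xi = \zeta - \kappa \log t - tG$, together with $g/r = 1 + O_*(g)$ and $G \leq rg$.
This gives
\begin{equation*}
  k \lambda \cdot \nabla \sigma = \frac g r \Big(\frac{k \zeta}{t} - \frac{\kappa k \log t}{t} - kG\Big) \approx \frac a t.
\end{equation*}
The terms of order $1/t$ in $\m N \phi$ cancel because $\kappa = \frac 1 2 \tr D + a$.
We are left with
\begin{equation*}
  \m R \approx \big(G^* - \tfrac 1 2 g^2\big) - \tfrac 1 2 |\lambda|^2 (a h'' + k^2).
\end{equation*}
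By Young's inequality, the starred error is at most $k^3 + g^3 + C_* t^{-6/5}$.
In view of \eqref{eq:G-margin} and \eqref{eq:h-margin}, we can therefore fix $\delta$, independently of $A$ and $L$, so that
\begin{equation}
  \label{eq:small}
  \pm \m R \geq k^3 - C_* t^{-6/5} \quad \text{when } k, g \leq \delta.
\end{equation}
For the upper sign this covers the whole region $\zeta \geq \zeta_0$, where $h_+'(\zeta_0) = \delta$.

\medskip
\emph{Large slopes.}
It remains to treat the lower sign when $\max\{k, g\} > \delta$.
Since $\lambda \cdot \xi \leq \zeta$ and $k \max\{\zeta, 0\} \leq C_*$, we have $k \lambda \cdot \nabla \sigma \leq C_*/t$.
Thus for large $t$,
\begin{equation*}
  |\nabla \phi|^2 \geq k^2 |\lambda|^2 + (1 - k)^2 g^2 - C_* t^{-1} \geq \tfrac 1 8 \min\{|\lambda|^2, 1\} \delta^2.
\end{equation*}
Also $|\nabla \phi| \leq |\lambda| + \Lambda$.
Because $H$ is positive away from $0$, we obtain $H(\nabla \phi) \geq c_2$ for some $c_2 \in (0, 1)$ independent of $A$ and $L$.
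By \eqref{eq:h-bounds} and \eqref{eq:third}, Lemma~\ref{lem:consistency} applies with $b_2 = b_3 = C/L + C_*/t$.
Hence
\begin{equation}
  \label{eq:large}
  \m R \leq \sup G^* + \frac C L + \frac{C_*}{t} - c_2 \leq -\frac{c_2}{2}
\end{equation}
once $A$ and $L$, and then $t$, are large.

\medskip
\emph{Conclusion.}
We define
\begin{equation*}
  V^\pm(n, \xi, \omega) \coloneqq \exp\Big(h(\zeta) - \zeta + \chi_{\lambda - \nabla \phi}(\omega) + \Theta(\omega) : \nabla^2 \phi \mp n^{-1/6}\Big).
\end{equation*}
Then \ref{key:V} follows from \eqref{eq:phi-derivatives} and \eqref{eq:h-bounds}.
When $x_0 = 0$, we have $V_n^\pm = \e^{nR(\lambda)} e_\lambda \exp([\phi]_n \mp n^{-1/6})$, so
\begin{equation*}
  \log \frac{V_{n+1}^\pm}{M V_n^\pm} = \m R \pm \big(n^{-1/6} - (n + 1)^{-1/6}\big).
\end{equation*}
The last term has order $n^{-7/6}$, which dominates $C_* n^{-6/5}$ for $n \geq n_0$.
Thus \eqref{eq:small} and \eqref{eq:large} give \ref{key:ineq}.
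For general $x_0$, we apply the same estimates to $\phi(t, \xi - x_0)$.
\qed

\end{document}
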